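\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Mh}{\widehat{\mathcal{M}}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fil}{\mathsf{F}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\newtheorem{situation}[definition]{Situation}
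\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title[Derived equivalence and the completed Grothendieck ring]{Derived equivalence and the completed Grothendieck ring via motivic Tamagawa numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent smooth projective complex varieties of dimension $n$ and Kodaira dimension at least $n-1$ have the same class in Kontsevich's completion of the Grothendieck ring of varieties. The bound $n-1$ is sharp. The same conclusion holds for Calabi--Yau varieties of any dimension which are fibred into derived equivalent curves of genus one. For elliptic K3 surfaces and their coprime Jacobians this establishes the conjecture of Kuznetsov--Shinder after completion, with no restriction on the index. Our proof recovers the class of a genus one curve from the volume of its stack of vector bundles of large rank, and then integrates along the fibres.
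\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two varieties with equivalent derived categories need not be birational, yet they are expected to share their motivic invariants. The universal additive invariant of a $k$-variety is its class in the Grothendieck ring $K_0(\mathsf{Var}_k)$. Let $\Lb$ be the class of the affine line and $\Mm_k=K_0(\mathsf{Var}_k)[\Lb^{-1}]$. Kuznetsov--Shinder \cite{KS} conjectured that derived equivalent simply connected varieties have the same class in $\Mm_k$, and Ito--Miura--Okawa--Ueda \cite{IMOU} raised the question for arbitrary smooth projective varieties.

We study this question in the completion $\Mh_k$ of $\Mm_k$ with respect to dimension, the ring in which motivic integrals take their values. For varieties of general type it has a positive answer. Indeed, derived equivalence implies $K$-equivalence by a theorem of Kawamata \cite{Kaw}, and $K$-equivalent varieties have the same class in $\Mh_k$ by a theorem of Kontsevich (see \cite{DL}). For $n$-folds of Kodaira dimension $n-2$ the answer is negative, because an abelian surface and its dual can have different classes \cite{Efi,IMOU}. We settle the case in between.

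\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be derived equivalent smooth projective complex varieties of dimension $n$. Assume that $\kappa(X,K_X)\geq n-1$ or $\kappa(X,-K_X)\geq n-1$. Then $[X]=[Y]$ in $\Mh_{\Cb}$.
\end{theorem}

Equality in $\Mh_{\Cb}$ is considerably finer than equality of Hodge numbers. For instance, it implies that the integral cohomology groups of $X$ and $Y$ are isomorphic, torsion included (Corollary \ref{cor:integral}).

Our method also applies to Calabi--Yau varieties. Here it suffices to have an equivalence of generic fibres.

\begin{theorem}\label{thm:CY}
Let $X$ and $Y$ be smooth projective complex varieties with torsion canonical bundles. Assume that there are dominant rational maps $X\dashrightarrow B\dashleftarrow Y$ whose generic fibres are birational to derived equivalent curves of genus one over $\Cb(B)$. Then $[X]=[Y]$ in $\Mh_{\Cb}$.
\end{theorem}

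This covers every elliptic K3 surface $X$ together with its Jacobians $\mathrm{Jac}^r(X)$, for $r$ prime to the multisection index. It also covers the Fourier--Mukai partners of elliptic Calabi--Yau threefolds constructed by Bridgeland--Maciocia \cite{BM2}. Both theorems rest on the following statement about curves over non-closed fields.

\begin{theorem}\label{thm:curves}
Let $C$ be a curve of genus one over a field $k$ of characteristic zero, and let $r$ be an integer prime to the period of $C$. Then $[C]=[\Pic^r(C)]$ in $\Mh_k$.
\end{theorem}

By Antieau--Krashen--Ward \cite{AKW}, these curves $\Pic^r(C)$ are, up to isomorphism, exactly the curves derived equivalent to $C$.

The completion is essential to our argument, and we do not prove the corresponding equalities in $\Mm_k$. Nor do we treat K3 surfaces without an elliptic fibration.

\subsubsection*{Strategy}

Let $Z_C(t)$ be Kapranov's zeta function of $C$. The motivic form of the statement that $\mathrm{SL}_N$ has Tamagawa number one is due to Behrend--Dhillon \cite{BD}. In genus one it says that the stack of rank $N$ bundles with fixed determinant has class
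\[
\frac{1}{\Lb-1}\prod_{i=2}^{N}Z_C(\Lb^{-i}).
\]
The Fourier--Mukai transform from $C$ to $C'=\Pic^r(C)$ does not send every vector bundle to a vector bundle. However, the codimension of the exceptions grows with the rank. In the limit we therefore obtain
\begin{equation}\label{eqn:tau}
\prod_{i\geq 2}Z_C(\Lb^{-i})=\prod_{i\geq 2}Z_{C'}(\Lb^{-i}).
\end{equation}
The left hand side is $1+[C]\Lb^{-2}$ plus terms of smaller dimension. A successive approximation shows that it determines $[C]$, and this proves Theorem \ref{thm:curves}.

The fibrations in Theorems \ref{thm:main} and \ref{thm:CY} are only rational maps, and we have no control over their degenerate fibres. We avoid these fibres by writing $[X]$ and $[Y]$ as motivic integrals over the arcs of the base. Comparing two fibrations in torsors under abelian varieties by integrating fibre by fibre is a technique of Groechenig--Wyss--Ziegler \cite{GWZ}; its motivic version, which uses N\'eron models, is due to Loeser--Wyss \cite{LW}. In our case the two integrands are classes of torsors under a one-dimensional group, and Theorem \ref{thm:curves} identifies them.

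\subsubsection*{Previously known cases}

Equality in $\Mm_k$ is known for several special families of derived equivalent varieties, by means of explicit projective geometry. Among them are the Pfaffian--Grassmannian threefolds \cite{Bor,Mar}, certain K3 surfaces of degrees $8$ and $2$ \cite{KS}, and K3 surfaces of degree $12$ \cite{HL,IMOU}. The work closest to ours is by Shinder--Zhang \cite{SZ}, who treat genus one curves and elliptic K3 surfaces of index $5$. This is the smallest index for which $C$ and $\Pic^r(C)$ can be non-isomorphic, and their proof uses the geometry of elliptic quintics.

Meinsma--Shinder \cite{MS} show that for a large class of elliptic K3 surfaces of Picard rank two, though not for all, every Fourier--Mukai partner is a Jacobian. Meinsma \cite{Mei} found hyperk\"ahler counterexamples to the Kuznetsov--Shinder conjecture in higher dimension.

\subsubsection*{Conventions}

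All fields have characteristic zero. A \emph{$k$-variety} is a separated $k$-scheme of finite type. Smooth projective varieties are geometrically connected, and curves of genus one are smooth and projective. A \emph{derived equivalence} is an exact equivalence of bounded derived categories of coherent sheaves which is linear over the base field.

The \emph{period} of a genus one curve $C$ is its order as a torsor under its Jacobian. The \emph{index} is the smallest positive degree of a line bundle on $C$. The period divides the index, and the two have the same prime factors. The torsor $\Pic^r(C)$ is the $r$-th multiple of $C$, so it only depends on $r$ modulo the period. We may and do assume $r>0$, and write
\[
\phi\colon C\to\Pic^r(C),\qquad x\mapsto\Oo(rx).
\]

\section{The completed Grothendieck ring}

\subsection{Families and stacks}

For $d\in\Zb$ let $\Fil_d\subset\Mm_k$ be the subgroup generated by the elements $[V]\Lb^{-i}$ with $\dim V-i\leq d$. By definition $\Mh_k$ is the limit of $\Mm_k/\Fil_d$ as $d\to-\infty$. We also write $\Fil_d$ for the kernel of $\Mh_k\to\Mm_k/\Fil_d$. Every element of $1+\Fil_{-1}$ is a unit in $\Mh_k$.

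Identities in $\Mh_k$ can be checked fibre by fibre.

\begin{lemma}\label{lemma:fibrewise}
Let $S$ be a $k$-variety, $V_1,\dots,V_l$ varieties over $S$, and $c_1,\dots,c_l\in\Zb[\Lb^{\pm1}]$. If $\sum_i c_i[V_{i,z}]=0$ in $\Mh_{k(z)}$ for every point $z\in S$, then $\sum_i c_i[V_i]=0$ in $\Mh_k$.
\end{lemma}

\begin{proof}
We may assume that $S$ is reduced. Fix $d$ and a generic point $z$ of $S$. In $\Mm_{k(z)}$ there is an identity $\sum_i c_i[V_{i,z}]=\sum_j\pm[W_j]\Lb^{-n_j}$ with $\dim W_j-n_j\leq d$. It is a consequence of finitely many isomorphisms and scissor relations. These spread out over an open neighbourhood $S'$ of $z$, whence $\sum_i c_i[V_i\times_SS']\in\Fil_{d+\dim S}$. Noetherian induction gives $\sum_i c_i[V_i]\in\Fil_{d+\dim S}$. Since $d$ is arbitrary, the lemma follows.
\end{proof}

The quotient stack of a $k$-variety $V$ by $\GL_N$ has the class $[V]/[\GL_N]\in\Mh_k$, which is independent of the presentation \cite[Section 2]{BD}. This class is additive for stratifications. It lies in $\Fil_d$ if the stack has dimension at most $d$. Passing to the total space of a vector bundle of rank $h$ multiplies it by $\Lb^h$.

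\subsection{Recovering a class from zeta values}

For a quasi-projective variety $V$ with symmetric powers $V^{(m)}$ put $Z_V(t)=\sum_{m\geq0}[V^{(m)}]t^m$. This series is multiplicative for stratifications. A lemma of Totaro gives $Z_{V\times\mathbb{A}^1}(t)=Z_V(\Lb t)$; see \cite[Lemma 4.4]{Got} and \cite[Chapter 7, \S1]{CNS}. Hence there is a group homomorphism
\[
\Mm_k\to1+t\Mm_k[[t]],\qquad a\mapsto Z_a(t)=\sum_{m\geq 0}\sigma^m(a)t^m,
\]
with $Z_{\Lb a}(t)=Z_a(\Lb t)$ and $\sigma^1(a)=a$. It satisfies
\begin{equation}\label{eqn:sigma}
\sigma^m(\Fil_d)\subset\Fil_{md}.
\end{equation}
Indeed, this is clear for the generators $[V]\Lb^{-i}$ with $V$ quasi-projective, and the series with constant term $1$ whose $m$-th coefficient lies in $\Fil_{md}$ form a group.

\begin{definition}
For $a\in\Fil_1\subset\Mm_k$ we define $\tau(a)=\prod_{i\geq2}Z_a(\Lb^{-i})\in\Mh_k$.
\end{definition}

By \eqref{eqn:sigma} the product converges to an element of $1+\Fil_{-1}$, and $\tau(a+a')=\tau(a)\tau(a')$.

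\begin{lemma}\label{lemma:log}
If $a\in\Fil_1$ satisfies $\tau(a)=1$, then $a=0$ in $\Mh_k$.
\end{lemma}

\begin{proof}
Suppose that $a\in\Fil_d$ with $d\leq1$. By \eqref{eqn:sigma} we have $\sigma^m(a)\Lb^{-im}\in\Fil_{m(d-i)}$. Since $2(d-2)\leq d-3$, expanding the product gives
\[
\tau(a)\equiv1+a\Lb^{-2}\pmod{\Fil_{d-3}}.
\]
Thus $a\in\Fil_{d-1}$, and we conclude by descending induction on $d$.
\end{proof}

\section{Vector bundles on curves of genus one}

In this section $C$ is a curve of genus one over $k$. We do not assume that it has a rational point.

\subsection{The unstable locus}

For a vector bundle $V$ we denote its slope by $\mu(V)$, and its extreme Harder--Narasimhan slopes by $\mu_{\max}(V)$ and $\mu_{\min}(V)$. The canonical bundle of $C$ is trivial, so $H^1(V)=0$ whenever $\mu_{\min}(V)>0$.

\begin{definition}
Let $N\geq1$ and let $\Lambda$ be a line bundle on $C$. We denote by $\Bc=\Bc(C,N,\Lambda)$ the reduced closed substack of the stack of rank $N$ vector bundles whose geometric points have determinant isomorphic to $\Lambda$. We write $\mu=\deg(\Lambda)/N$. For $s>0$ we let $\Bc^{<s}\subset\Bc$ be the open substack where $\mu_{\max}<\mu+s$.
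\end{definition}

An isomorphism of the determinant with $\Lambda$ is not part of the data. Over an algebraically closed field the Grothendieck group of coherent sheaves on $C$ is $\Zb\oplus\Pic(C)$. Hence the geometric points of $\Bc$ are precisely the vector bundles with a given class in this group.

\begin{lemma}\label{lemma:codim}
For $s>0$, the closed substacks of $\Bc$ defined by $\mu_{\max}\geq\mu+s$ and by $\mu_{\min}\leq\mu-s$ both have dimension at most $-Ns$. Moreover $\dim\Bc\leq0$.
\end{lemma}

\begin{proof}
The stack of all rank $N$ bundles on $C$ has dimension $0$. Its Harder--Narasimhan stratum with ranks $N_1,\dots,N_l$ and slopes $\mu_1>\dots>\mu_l$ has codimension $\sum_{i<j}N_iN_j(\mu_i-\mu_j)$, see \cite[Section 7]{AB}. The terms with $i=1$ add up to $N_1N(\mu_1-\mu)$, and those with $j=l$ add up to $N_lN(\mu-\mu_l)$.
\end{proof}

Each $\Bc^{<s}$ is the quotient of a variety by a general linear group. By the lemma, the classes $[\Bc^{<s}]$ converge in $\Mh_k$ as $s\to\infty$. We denote the limit by $[\Bc]$.

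\subsection{The Tamagawa number formula}

The next proposition is a variant of the formula of Behrend--Dhillon \cite{BD}. We follow their argument, which uses the matrix divisors of Bifet--Ghione--Letizia \cite{BGL}. We give the details because we need an arbitrary determinant on a curve without rational points.

\begin{proposition}\label{prop:tamagawa}
We have $(\Lb-1)[\Bc(C,N,\Lambda)]=\prod_{i=2}^NZ_C(\Lb^{-i})$ in $\Mh_k$.
\end{proposition}

\begin{proof}
Let $H$ be a line bundle on $C$ of large degree, and put $m=N(\deg H-\mu)$. Let $Q$ be the closed subvariety of the Quot scheme which parametrises subsheaves $V\subset H^{\oplus N}$ of colength $m$ with $\det V\simeq\Lambda$. We compute the limit of $\Lb^{-Nm}[Q]$ for $\deg H\to\infty$ in two ways.

\emph{Step 1: the limit is $[\Bc]$.} The fibre of $Q\to\Bc$ over $V$ is the set of injective maps in $\Hom(V,H)^{\oplus N}$, and $\chi(V,H)=m$. If this fibre is non-empty, then $\Ext^1(V,H)=\Hom(H,V)^\vee$ has dimension at most $N$. So all fibres have dimension at most $N(m+N)$. Put $s=(\deg H-\mu)/2$. By Lemma \ref{lemma:codim}, the part of $Q$ which does not lie over $\Bc^{<s}$ has dimension at most $Nm+N^2-Ns$.

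For $V$ in $\Bc^{<s}$ we have $\mu_{\min}(V^\vee\otimes H)>s$. Hence the spaces $\Hom(V,H)^{\oplus N}$ form a vector bundle of rank $Nm$ on $\Bc^{<s}$. Moreover, the values of a map $V\to H$ can be prescribed at any $\lfloor s\rfloor$ distinct geometric points. If $(\psi_1,\dots,\psi_N)$ is not injective, then some $\psi_i$ vanishes on the subbundle $\bigcap_{j<i}\ker\psi_j$, which is non-zero. For fixed $\psi_1,\dots,\psi_{i-1}$ this imposes at least $\lfloor s\rfloor$ independent linear conditions on $\psi_i$. Thus the non-injective maps have codimension at least $\lfloor s\rfloor$ in each fibre. Altogether we obtain
\[
\Lb^{-Nm}[Q]\equiv[\Bc^{<s}]\pmod{\Fil_{N^2-\lfloor s\rfloor}}.
\]

\emph{Step 2: the limit is $(\Lb-1)^{-1}\prod_{i=2}^NZ_C(\Lb^{-i})$.} Let $V_i$ be the intersection of $V$ with the first $i$ summands of $H^{\oplus N}$. Its image in the $i$-th summand is $H(-D_i)$ for an effective divisor $D_i$, say of degree $m_i$. Then $\sum_im_i=m$, and $(D_1,\dots,D_N)$ lies in the variety
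\[
P_{m_1,\dots,m_N}=\Big\{(D_i)\in\prod_iC^{(m_i)}\ \Big|\ \Oo\big(\textstyle\sum_iD_i\big)\simeq H^{\otimes N}\otimes\Lambda^{-1}\Big\}.
\]
Given $V_{i-1}$ and $D_i$, the possible $V_i$ correspond to the elements of $\Hom(H(-D_i),H^{\oplus(i-1)}/V_{i-1})$. This is a vector space of dimension $m_1+\dots+m_{i-1}$. We obtain a tower of vector bundles of total rank $\sum_i(N-i)m_i$ over each $P_{m_1,\dots,m_N}$. The disjoint union of these towers maps to $Q$, bijectively on points with values in any field. Therefore
\[
\Lb^{-Nm}[Q]=\sum_{m_1+\dots+m_N=m}[P_{m_1,\dots,m_N}]\,\Lb^{-\sum_iim_i}.
\]
Since $\dim P_{m_1,\dots,m_N}\leq m$, each summand lies in $\Fil_{-(m_2+\dots+m_N)}$. So we may pass to the limit termwise, with $m_2,\dots,m_N$ fixed and $m_1\to\infty$.

For $m_1>0$, the spaces of sections of $H^{\otimes N}\otimes\Lambda^{-1}(-D_2-\dots-D_N)$ form a vector bundle of rank $m_1$ on $\prod_{i\geq2}C^{(m_i)}$, and $P_{m_1,\dots,m_N}$ is its projectivisation. The corresponding summand equals
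\[
\frac{1-\Lb^{-m_1}}{\Lb-1}\prod_{i=2}^N[C^{(m_i)}]\Lb^{-im_i}.
\]
Letting $m_1\to\infty$ and summing over $m_2,\dots,m_N$ gives the asserted limit.
\end{proof}

\subsection{The Fourier--Mukai transform in large rank}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Put $C'=\Pic^r(C)$. The obstruction to the existence of a universal line bundle on $C\times C'$ is a Brauer class on $C'$, which is killed by $r$ and by the index of $C$. Hence a universal line bundle $\Pc$ exists. The functor $\Phi\colon D^b(C)\to D^b(C')$ with kernel $\Pc$ is an equivalence, because over an algebraic closure it is Mukai's equivalence \cite{Muk} up to twists by line bundles (see also \cite{AKW}).

For a geometric point $x$ of $C$, the object $\Phi(\Oo_x)=\Pc_x$ is a line bundle on $C'$. We denote its degree by $\lambda$. The object $G=\Phi(\Oo_C)$ is a vector bundle of rank $r$. From $\chi(G,\Pc_x)=\chi(\Oo_C,\Oo_x)=1$ we get
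\[
\lambda-\mu(G)=1/r.
\]

Fix $N\geq1$, and consider the stacks
\[
\Bc=\Bc(C,N,\Oo_C),\qquad\Bc'=\Bc\big(C',Nr,(\det G)^{\otimes N}\big).
\]
Their geometric points are the vector bundles of class $N[\Oo_C]$ and $N[G]$ respectively, and these classes correspond under $\Phi$. Let $\Uc\subset\Bc$ be the open substack of those $V$ for which $\Phi(V)$ is a vector bundle in degree $0$. Define $\Uc'\subset\Bc'$ in the same way using $\Phi^{-1}$. Since both functors commute with base change, they induce an isomorphism $\Uc\simeq\Uc'$.

A bundle $V$ lies in $\Uc$ if and only if $H^1(V\otimes M)=0$ for all line bundles $M$ of degree $r$. This condition implies $\mu_{\min}(V)\geq-r$, so $\Uc$ is of finite type. It is implied by $\mu_{\min}(V)>-r$. By Lemma \ref{lemma:codim} the complement of $\Uc$ has dimension at most $-Nr$.

Let $V'$ be a bundle in $\Bc'$ with $\mu_{\max}(V')<\lambda$. For every $x$ the complex
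\[
R\Hom(\Phi^{-1}V',\Oo_x)=R\Hom(V',\Pc_x)
\]
is concentrated in degree $0$, so $V'$ lies in $\Uc'$. By Lemma \ref{lemma:codim}, applied with rank $Nr$ and $s=1/r$, the complement of $\Uc'$ has dimension at most $-N$.

It follows that $[\Bc]\equiv[\Uc]=[\Uc']\equiv[\Bc']$ modulo $\Fil_{-N}$. By Proposition \ref{prop:tamagawa} this means
\[
\prod_{i=2}^NZ_C(\Lb^{-i})\equiv\prod_{i=2}^{Nr}Z_{C'}(\Lb^{-i})\pmod{\Fil_{1-N}}.
\]
For $N\to\infty$ we obtain \eqref{eqn:tau}, that is, $\tau([C]-[C'])=1$. Lemma \ref{lemma:log} now gives $[C]=[C']$ in $\Mh_k$.
\end{proof}

\section{Motivic integration}

\subsection{Volumes of curves over Laurent series fields}

Let $R=k[[t]]$ and $F=k((t))$. Let $C$ be a curve of genus one over $F$ with a non-zero regular $1$-form $\omega$. We recall two descriptions of its motivic volume, due to Loeser--Sebag \cite[Section 4]{LS} (see also \cite[Chapter 7, \S5]{CNS}). Our normalisation differs from theirs by a factor $\Lb$.

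Let $\mathcal{X}$ be a flat proper $R$-model of $C$. Its \emph{arcs} are its points with values in the $R$-algebras $k'[[t]]$, for field extensions $k'/k$. A cylinder $S$ of arcs has measure $\meas(S)=\lim_l[S'_l]\Lb^{-l}$, where $S'_l$ is the image of $S$ modulo $t^{l+1}$. For an arc $x$, let $\ord_{\mathcal{X}}(\omega)(x)$ be the order of $\omega$ with respect to the lattice $x^*\Omega^1_{\mathcal{X}/R}/(\text{torsion})$. Then
\begin{equation}\label{eqn:vol1}
\vol(C,\omega)=\int\Lb^{-\ord_{\mathcal{X}}(\omega)}\,d\meas\in\Mh_k
\end{equation}
is independent of $\mathcal{X}$. If $\mathcal{C}$ is a weak N\'eron model of $C$, then
\begin{equation}\label{eqn:vol2}
\vol(C,\omega)=\sum_D[D]\,\Lb^{-\ord_D\omega},
\end{equation}
where $D$ runs through the connected components of the special fibre of $\mathcal{C}$. In particular the volume is zero if $C$ has no point over any finite unramified extension of $F$.

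\subsection{Integration along the fibres}

We write $J_mX$ for the scheme of $m$-jets of a variety $X$.

\begin{situation}\label{sit}
Let $f\colon X\to B$ be a morphism of smooth projective complex varieties of dimensions $n$ and $n-1$. Let $U\subset B$ be a dense open subset over which $f$ is smooth with fibres of genus one, and put $\Delta=B\setminus U$. We fix a nowhere vanishing top degree form $\beta$ on $U$ and a nowhere vanishing relative $1$-form $\omega$ on $f^{-1}(U)$. We regard $\Omega=f^*\beta\wedge\omega$ as a rational form on $X$.
\end{situation}

The following is a form of Fubini's theorem at a finite level, suited to Lemma \ref{lemma:fibrewise}.

\begin{proposition}\label{prop:fubini}
In Situation \ref{sit} there is an integer $c\geq1$ with the following property. Let $e\geq0$ and $m\geq2ce$. Let $z\in J_mB$ be a point with $\ord_z\Delta\leq e$, let $b\in B(k(z)[[t]])$ be a lift of $z$, and let $X_b$ be the fibre of $f$ over the generic point of $b$.
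\begin{enumerate}
\item[(a)] Every point of the fibre $(J_mX)_z$ has the same $(m-ce)$-jet as an arc of $X$ lying over $b$.
\item[(b)] In $\Mh_{k(z)}$ we have
\[
\sum_j\big[\{x\in(J_mX)_z\mid\ord_x\Omega=j\}\big]\,\Lb^{-j}=\Lb^{m-\ord_b\beta}\vol(X_b,\omega).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal{J}\subset\Oo_X$ be the ideal generated by the maximal minors of $df$. Both its zero locus and the divisor of $\Omega$ lie over $\Delta$. Choose $c$ such that the $c$-th power of the ideal of $\Delta$ maps into $\mathcal{J}$, and into the ideals of the positive and negative parts of $\dv\Omega$. On jets over $b$ these three ideals have order at most $ce$, so their orders are determined by the $ce$-jet.

Fix $d\leq ce$ and $j$. For $ce\leq l\leq\infty$ let $S_l$ be the set of $l$-jets $x$ over $b$ with $\ord_x\mathcal{J}=d$ and $\ord_x\Omega=j$. Let $S'_l\subset S_l$ be the image of $S_\infty$. We claim that for $ce\leq l<\infty$:
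\begin{enumerate}
\item[(i)] truncation maps $S_{l+d}$ onto $S'_l$, and the fibres are affine spaces of dimension $2d$;
\item[(ii)] the fibres of $S'_{l+1}\to S'_l$ are affine lines.
\end{enumerate}

This is the usual application of Hensel's lemma, as in \cite[Lemma 4.1]{DL}. We use \'etale coordinates on $X$ and $B$, and put $R'=k'[[t]]$ for an algebraically closed extension $k'$ of $k(z)$. Let $x\in X(R')$ be an arc with $\ord_x\mathcal{J}=d$. The Jacobian matrix $A$ of $f$ along $x$ has size $(n-1)\times n$, and the orders of its elementary divisors add up to $d$. In particular $AA'=t^d\cdot\mathrm{id}$ for some matrix $A'$ over $R'$. For $v\in R'^n$ we have
\[
f(x+t^{l+1}v)=f(x)+t^{l+1}\big(Av+t^{l+1}\rho(v)\big),
\]
where $\rho$ is a vector of convergent power series over $R'$. As $l\geq d$, the bracket equals $A\big(v+t^{l+1-d}A'\rho(v)\big)$. The map $v\mapsto v+t^{l+1-d}A'\rho(v)$ is a bijection of $R'^n$, and it is the identity modulo $t$.

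Consequently, if $f(x)\equiv b$ modulo $t^{l+d+1}$, then $x$ is congruent modulo $t^{l+1}$ to an arc over $b$. Now suppose that $f(x)=b$. The fibre in (i) over the $l$-jet of $x$ is the kernel of $A$ on $(R'/t^d)^n$, which has dimension $2d$. The fibre in (ii) is the reduction modulo $t$ of $\ker A$, which is a line. In both cases the fibre is an affine-linear subspace in our coordinates. It is therefore an affine space already over the residue field of the given point of $S'_l$. This proves the claim, and (a) follows from (i).

By (i) and (ii) we have
\[
[S_m]=\Lb^{2d}[S'_{m-d}]=\Lb^{m+d}\meas(S_\infty).
\]
Here $S_\infty$ is regarded as a cylinder of arcs on the closure $\mathcal{X}$ of $X_b$ in $X\times_B\Spec k(z)[[t]]$. The image of the wedge product $f^*\omega_B\otimes\Omega^1_{X/B}\to\omega_X$ is $\mathcal{J}\omega_X$. Hence on $S_\infty$ we have
\[
j=\ord_b\beta+\ord_{\mathcal{X}}(\omega)+d.
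\]
Summing $[S_m]\Lb^{-j}$ over $d$ and $j$, and using \eqref{eqn:vol1}, we obtain (b).
\end{proof}

\section{Comparison of genus one fibrations}

\subsection{Crepant pairs}

The following notion is an analogue of $K$-equivalence, in which a fibre product takes the place of the graph of a birational map.

\begin{definition}\label{def:pair}
Two smooth projective complex varieties $X$ and $Y$ form a \emph{crepant pair of genus one fibrations} if there are a smooth projective variety $B$ with function field $K$, a genus one curve $C$ over $K$, and an integer $r$ prime to its period, such that the following conditions hold.
\begin{enumerate}
\item[(a)] The function fields of $X$ and $Y$ are identified with those of $C$ and $C'=\Pic^r(C)$.
\item[(b)] On a smooth projective complex model $W$ of $C\times_KC'$ for which the projections $p\colon W\to X$ and $q\colon W\to Y$ are morphisms, we have $p^*K_X\sim_{\Qb}q^*K_Y$.
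\end{enumerate}
\end{definition}

Condition (b) does not depend on the choice of $W$.

\begin{theorem}\label{thm:comparison}
If $X$ and $Y$ form a crepant pair of genus one fibrations, then $[X]=[Y]$ in $\Mh_{\Cb}$.
\end{theorem}

We fix some notation for the proof. Choose smooth projective modifications $\widetilde X\to X$ and $\widetilde Y\to Y$ on which the maps to $B$ become morphisms. Their generic fibres are $C$ and $C'$. We take for $W$ a resolution of the main component of $\widetilde X\times_B\widetilde Y$ which is an isomorphism over the generic point of $B$.

Choose a non-zero rational top degree form $\beta$ on $B$ and a non-zero regular $1$-form $\omega'$ on $C'$, and put $\omega=\phi^*\omega'$. This gives rational top degree forms $\Omega_X=\beta\wedge\omega$ and $\Omega_Y=\beta\wedge\omega'$. We denote their divisors on $X$ and $Y$ by $D_X$ and $D_Y$. A divisor on a variety over $B$ is called \emph{vertical} if none of its components dominates $B$.

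\begin{lemma}\label{lemma:divisors}
The pullbacks of $D_X$ to $\widetilde X$ and of $D_Y$ to $\widetilde Y$ are vertical, and $p^*D_X=q^*D_Y$ as divisors on $W$.
\end{lemma}

\begin{proof}
The pullback of $D_X$ to $\widetilde X$ is $\dv_{\widetilde X}\Omega_X-K_{\widetilde X/X}$. Its restriction to $C$ is thus the negative of an effective divisor. Restricting condition (b) to a geometric fibre of $C\times_KC'\to C'$ shows that this divisor has degree zero, so it vanishes. The same argument applies to $Y$.

By (b) we have $l(p^*D_X-q^*D_Y)=\dv w$ for some $l>0$ and some rational function $w$ on $W$. This divisor is vertical, hence $w\in K^\times$. Let $\Gamma$ be a resolution of the closure in $W$ of the graph of $\phi$. It is birational over $X$ and generically finite over $Y$. The forms $\Omega_X$ and $\Omega_Y$ have the same pullback to $\Gamma$. Therefore
\[
\dv_\Gamma w=l\,(K_{\Gamma/Y}-K_{\Gamma/X}).
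\]
The ramification divisor $K_{\Gamma/Y}$ is effective, and $K_{\Gamma/X}$ is exceptional over $X$. Pushing forward to $X$ gives $\dv_Xw\geq0$, so $w$ is constant.
\end{proof}

\subsection{Volumes of the fibres}

\begin{lemma}[Key Lemma]\label{lemma:key}
Let $C$ be a genus one curve over $F=k((t))$, let $r$ be prime to its period, and let $\omega'$ be a non-zero regular $1$-form on $C'=\Pic^r(C)$. Then $\vol(C,\phi^*\omega')=\vol(C',\omega')$ in $\Mh_k$.
\end{lemma}

\begin{proof}
Let $E$ be the Jacobian of $C$, let $\mathcal{E}$ be its N\'eron model over $k[[t]]$, and let $G$ be the special fibre of $\mathcal{E}$. The map $\phi$ is equivariant with respect to $[r]\colon E\to E$. Regular $1$-forms on an $E$-torsor are canonically identified with those on $E$, and under this identification $\phi^*$ is multiplication by the unit $r$. So we have to compare the volumes of $C$ and $C'$ with respect to one fixed form on $E$. In this formulation we are free to change $r$ modulo the period.

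The torsors $C$ and $C'$ generate the same subgroup of $H^1(F,E)$. Hence they have points over the same extensions of $F$. If they have no point over a finite unramified extension, both volumes vanish.

Otherwise they have N\'eron models $\mathcal{C}$ and $\mathcal{C}'$, which are $\mathcal{E}$-torsors \cite[Section 6.5]{BLR}. Denote their special fibres by $T$ and $T'$. Our form has the same order along every component of $T$ and of $T'$, namely its order along $G$. By \eqref{eqn:vol2} it remains to show that $[T]=[T']$.

By Dirichlet's theorem we may take $r$ to be an arbitrarily large prime. The N\'eron property extends $\phi$ to the models. This gives a map $T\to T'$ which is equivariant with respect to $[r]\colon G\to G$. There are two cases.

\begin{itemize}
\item[(1)] If $G$ is an elliptic curve, then $T$ is a genus one curve over $k$ and $T'\simeq\Pic^r(T)$. For large $r$, Theorem \ref{thm:curves} gives $[T]=[T']$.
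\item[(2)] Otherwise the neutral component $G^\circ$ is $\mathbb{G}_a$ or a one-dimensional torus. For $r$ prime to the order of $\pi_0(G)$, the map $\pi_0(T)\to\pi_0(T')$ is an isomorphism of finite \'etale $k$-schemes. Over a point of this scheme with residue field $k'$, the fibre of $T$ is a $G^\circ$-torsor, and the fibre of $T'$ is its $r$-th multiple. The group $H^1(k',G^\circ)$ is killed by $2$ and $r$ is odd. Hence $T\simeq T'$ as $k$-varieties.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of the comparison theorem}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Choose a dense open subset $U\subset B$, with complement $\Delta$, so small that the following conditions hold.
\begin{itemize}
\item Both $(\widetilde X,\beta,\omega)$ and $(\widetilde Y,\beta,\omega')$ are as in Situation \ref{sit}.
\item We have $\widetilde Y_U=\Pic^r(\widetilde X_U/U)$, and $\widetilde X_U$ carries a line bundle whose degree on the fibres is prime to $r$.
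\item The pullbacks of $D_X$ and $D_Y$ lie over $\Delta$, and $W_U=\widetilde X_U\times_U\widetilde Y_U$.
\end{itemize}

For $e\geq0$ and $m$ large in terms of $e$, put
\[
I_e(X)=\Lb^{-mn}\sum_j\big[\{x\in J_m\widetilde X\mid\ord_x\Delta\leq e,\ \ord_xK_{\widetilde X/X}=j\}\big]\,\Lb^{-j},
\]
where $n=\dim X$. This is the motivic integral of $\Lb^{-\ord K_{\widetilde X/X}}$ over the arcs with $\ord\Delta\leq e$. The measure of the remaining arcs tends to zero as $e\to\infty$. So Kontsevich's change of variables formula \cite[Lemma 3.3]{DL} gives $\lim_eI_e(X)=[X]$. We define $I_e(Y)$ in the same way, and it suffices to prove $I_e(X)=I_e(Y)$.

Both sides are combinations of varieties over $J_mB$. By Lemma \ref{lemma:fibrewise} we may compare their fibres over a point $z\in J_mB$ with $\ord_z\Delta\leq e$. Choose a lift $b\in B(k(z)[[t]])$ of $z$.

Let $x$ and $y$ be points of $\widetilde X_b$ and $\widetilde Y_b$ with values in a valued extension of $k(z)((t))$. The pair $(x,y)$ is a point of $W$, and it extends to the valuation ring since $W$ is proper. Lemma \ref{lemma:divisors} gives $\ord_xD_X=\ord_yD_Y$. As $x$ and $y$ vary independently, both sides are equal to a constant $a(b)$. By Proposition \ref{prop:fubini}(a), for $m$ large in terms of $e$, the order of $D_X$ on $(J_m\widetilde X)_z$ and the order of $D_Y$ on $(J_m\widetilde Y)_z$ are also identically equal to $a(b)$.

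If these two fibres are empty there is nothing to prove. Otherwise $a(b)$ is an integer. On the first fibre we have $\ord K_{\widetilde X/X}=\ord\Omega_X-a(b)$, where the order of $\Omega_X$ is taken on $\widetilde X$, and likewise on the second. By Proposition \ref{prop:fubini}(b), the fibres of $\Lb^{mn}I_e(X)$ and $\Lb^{mn}I_e(Y)$ over $z$ are therefore
\[
\Lb^{m+a(b)-\ord_b\beta}\vol(\widetilde X_b,\phi^*\omega')\qquad\text{and}\qquad\Lb^{m+a(b)-\ord_b\beta}\vol(\widetilde Y_b,\omega').
\]
By the choice of $U$ we have $\widetilde Y_b=\Pic^r(\widetilde X_b)$, and the period of $\widetilde X_b$ is prime to $r$. The two expressions thus agree in $\Mh_{k(z)}$ by Key Lemma \ref{lemma:key}.
\end{proof}

\section{The conjecture of Kuznetsov--Shinder after completion}

\subsection{Calabi--Yau varieties}

We use the following classification.

\begin{theorem}[Antieau--Krashen--Ward \cite{AKW}]\label{thm:AKW}
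If two genus one curves $C$ and $C'$ over a field are derived equivalent, then $C'$ is isomorphic as a curve to $\Pic^r(C)$ for some $r$ prime to the period of $C$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
We may assume that $B$ is smooth and projective. Condition (a) of Definition \ref{def:pair} holds by Theorem \ref{thm:AKW}. Condition (b) holds because $K_X$ and $K_Y$ are torsion. So Theorem \ref{thm:comparison} applies.
\end{proof}

\subsection{Varieties of large Kodaira dimension}

Let $\Phi\colon D^b(X)\to D^b(Y)$ be a derived equivalence of smooth projective complex varieties. By Orlov's theorem it has a kernel $P\in D^b(X\times Y)$. We write $p$ and $q$ for the two projections. The facts collected in the next lemma are due to Orlov, Kawamata \cite{Kaw} and Toda \cite{Tod}; see also \cite[Chapter 6]{Huy}.

\begin{lemma}\label{lemma:kernel}
There is an isomorphism of graded rings $\bigoplus_{m\in\Zb}H^0(X,\omega_X^m)\simeq\bigoplus_{m\in\Zb}H^0(Y,\omega_Y^m)$, written $s\mapsto s'$, such that $\Phi$ intertwines multiplication by $s$ with multiplication by $s'$. Moreover:
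\begin{enumerate}
\item[(a)] for $(x,y)\in\Supp P$ and homogeneous $s$, we have $s(x)=0$ if and only if $s'(y)=0$;
\item[(b)] for every smooth projective variety $W$ mapping to $\Supp P$, we have $p^*K_X\sim_{\Qb}q^*K_Y$ on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left and right adjoints of $\Phi$ agree. This yields an isomorphism $P\otimes p^*\omega_X\simeq P\otimes q^*\omega_Y$, which we fix, and hence isomorphisms for all tensor powers. Convolution with $P$ defines equivalences from $D^b(X\times X)$ and from $D^b(Y\times Y)$ to $D^b(X\times Y)$. Applying them to sheaves on the diagonals, we obtain
\[
H^0(X,\omega_X^m)=\Hom(P,P\otimes p^*\omega_X^m)\simeq\Hom(P,P\otimes q^*\omega_Y^m)=H^0(Y,\omega_Y^m).
\]
By construction $p^*s$ and $q^*s'$ induce the same morphism on $P$. This gives the first assertion, and (a) follows by taking the derived fibre at $(x,y)$.

For (b), choose a cohomology sheaf of positive rank of the derived pullback of $P$ to $W$. Its twists by $p^*\omega_X$ and $q^*\omega_Y$ are isomorphic. Taking determinants proves the claim.
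\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We distinguish two cases.

\emph{Case 1: the image of some closed point under $\Phi$ or $\Phi^{-1}$ has zero-dimensional support.} Then $\Supp P$ contains the graph of a birational map $X\dashrightarrow Y$, see \cite[Lemma 4.5 and Corollary 6.14]{Huy}. Let $W$ be a resolution of this graph. By Lemma \ref{lemma:kernel}(b), a positive multiple of $K_{W/Y}-K_{W/X}$ is the divisor of a rational function. This function is regular on $X$, hence constant. So $K_{W/X}=K_{W/Y}$, and the change of variables formula gives $[X]=[Y]$.

\emph{Case 2: all these images have support of positive dimension.} We show that $X$ and $Y$ form a crepant pair of genus one fibrations.

Choose $\epsilon=\pm1$ with $\kappa(X,\epsilon K_X)\geq n-1$. By a \emph{section} we mean a non-zero global section of $\omega_X^{\epsilon m}$ for some $m>0$. Let $K\subset\Cb(X)$ be the field generated by the ratios of sections of equal degree. It has transcendence degree $\kappa(X,\epsilon K_X)$, and $s\mapsto s'$ identifies it with the analogous subfield of $\Cb(Y)$. It is algebraically closed in both function fields \cite[Section 1]{Mor}.

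Choose sections $s_0,\dots,s_l$ of equal degree such that the $s_i/s_0$ generate $K$. Put $X^\circ=\{s_0\neq0\}$ and $Y^\circ=\{s_0'\neq0\}$. The ratios define dominant morphisms $f\colon X^\circ\to B^\circ$ and $g\colon Y^\circ\to B^\circ$ to an affine variety with function field $K$. Their general fibres are smooth and irreducible. Lemma \ref{lemma:kernel}(a), applied to the linear combinations of the $s_i$, shows that
\[
\Supp P\cap(X^\circ\times Y)=\Supp P\cap(X\times Y^\circ)\subset X^\circ\times_{B^\circ}Y^\circ.
\]
Thus for general $x$ the fibre $g^{-1}(f(x))$ contains the support of $\Phi(\Oo_x)$, which is complete and of positive dimension. Since this fibre is irreducible of dimension at most one, it is a complete curve and coincides with the support. The same reasoning applies to $f$.

It follows that the generic fibres $C$ of $f$ and $C'$ of $g$ are smooth projective curves over $K$, and that $\Supp P$ contains the closure of $C\times_KC'$. The sections $s_0$ and $s_0'$ show that both curves have torsion canonical bundle, so they have genus one. Condition (b) of Definition \ref{def:pair} holds by Lemma \ref{lemma:kernel}(b).

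It remains to verify condition (a). The scheme $C$ is the intersection of the open subsets $\{s\neq0\}$ of $X$, where $s$ runs through all sections. Hence $D^b(C)$ is the Verdier quotient of $D^b(X)$ by the subcategory of complexes supported on the zero locus of some section. The category $D^b(C')$ has the same description in terms of $Y$. By Lemma \ref{lemma:kernel}(a) the two subcategories correspond under $\Phi$, so we obtain an equivalence $D^b(C)\simeq D^b(C')$. It is $K$-linear, because $\Phi$ intertwines multiplication by $s$ and by $s'$. Theorem \ref{thm:AKW} now gives condition (a), and we conclude by Theorem \ref{thm:comparison}.
\end{proof}

\subsection{Consequences and sharpness}

\begin{corollary}
Let $X$ be a smooth projective complex surface which is neither a K3 surface nor an abelian surface. Then every Fourier--Mukai partner of $X$ has the same class as $X$ in $\Mh_{\Cb}$.
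\end{corollary}

\begin{proof}
By Bridgeland--Maciocia \cite{BM1} and Kawamata \cite{Kaw}, such a surface has a non-isomorphic partner only if it has a relatively minimal elliptic fibration and $K_X$ is not numerically trivial. The canonical bundle formula then shows that $K_X$ or $-K_X$ has Iitaka dimension one.
\end{proof}

\begin{corollary}\label{cor:integral}
In the situation of Theorem \ref{thm:main} or Theorem \ref{thm:CY}, the groups $H^j(X,\Zb)$ and $H^j(Y,\Zb)$ are isomorphic for every $j$.
\end{corollary}

\begin{proof}
We use an invariant introduced by Ekedahl \cite{Eke}. Let $\mathsf{A}$ be the Grothendieck group of finitely generated abelian groups with respect to direct sums. By Bittner's presentation \cite{Bit} and the blow-up formula, there is a homomorphism $h^j\colon\Mm_{\Cb}\to\mathsf{A}$ with $h^j([V]\Lb^{-i})=[H^{j+2i}(V,\Zb)]$ for smooth projective $V$. It vanishes on $\Fil_d$ for $2d<j$, so it extends to $\Mh_{\Cb}$. A finitely generated abelian group is determined by its class in $\mathsf{A}$.
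\end{proof}

\begin{rmk}
The bound in Theorem \ref{thm:main} is sharp for every $n\geq2$. Let $A$ be an abelian surface with $\mathrm{End}(A)=\Zb$ which is not isomorphic to its dual $A^\vee$. Let $V$ be a smooth projective variety of dimension $n-2$ with $\epsilon K_V$ ample, where $\epsilon=\pm1$. Then $X=A\times V$ and $Y=A^\vee\times V$ are derived equivalent \cite{Muk}, and $\kappa(X,\epsilon K_X)=n-2$.

The homomorphism $h^1$ can equally be defined with values in the split Grothendieck group of polarisable integral Hodge structures. It then sends $[X]-[Y]$ to $[H^1(A,\Zb)]-[H^1(A^\vee,\Zb)]$, which is non-zero by Efimov \cite{Efi}. Hence $[X]\neq[Y]$ in $\Mh_{\Cb}$.
\end{rmk}

\end{document}
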